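\documentclass[11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Tbar}{\overline{\mathcal{T}}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\sign}{\operatorname{sign}}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
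\newtheorem{definition}[theorem]{Definition}

\title{Bounded cohomology of moduli spaces of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the stable range, every rational characteristic class of surface bundles is a polynomial in the Miller--Morita--Mumford classes $\kappa_i$. For odd $i$ these classes are represented by bounded cocycles, and Morita asked whether the same is true for even $i$. This paper determines which classes are bounded, in every genus and every degree.

We prove that a real cohomology class of a mapping class group is bounded if and only if it extends over the Deligne--Mumford compactification. It follows that all tautological classes are bounded. A second, independent argument shows that the norm of $\kappa_i$ grows at most quadratically with the genus.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

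We begin with the notion of a bounded class. For a group $\Gamma$, a class $\alpha\in H^k(\Gamma;\R)$ is represented by invariant cocycles $c:\Gamma^{k+1}\to\R$. Its \emph{norm} $\|\alpha\|\in[0,\infty]$ is the infimum of $\sup|c|$ over these, and $\alpha$ is \emph{bounded} if its norm is finite. Dually, the Gromov seminorm $\|z\|$ of a real homology class is the infimum of the $\ell^1$-norms of the cycles representing it. By the Hahn--Banach theorem, $\|\alpha\|$ is the least $C$ such that
\begin{equation}\label{eq:duality}
|\langle\alpha,z\rangle|\le C\,\|z\|\qquad\text{for all } z\in H_k(\Gamma;\R);
\end{equation}
see \cite{Gromov}.

Let $\Gamma_g^n$ be the pure mapping class group of an oriented surface of genus $g$ with $n$ punctures, where $2g-2+n>0$, and write $\Gamma_g=\Gamma_g^0$. Its cohomology classes are the characteristic classes of surface bundles with $n$ disjoint sections. For a bounded class, \eqref{eq:duality} is an inequality of Milnor--Wood type, which controls a characteristic number of the bundle by the simplicial volume of the base. The real cohomology of $\Gamma_g^n$ is also that of the moduli space $\cM_{g,n}$, an open subset of the space $\Mbar_{g,n}$ of stable curves. Our main result is a complete description of the bounded classes.

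\begin{MainThm}\label{thm:A}
A class in $H^k(\Gamma_g^n;\R)=H^k(\cM_{g,n};\R)$ is bounded if and only if it is the restriction of a class in $H^k(\Mbar_{g,n};\R)$.
\end{MainThm}

In the language of mixed Hodge theory \cite{Deligne}, the bounded classes form the lowest weight part $W_kH^k(\cM_{g,n})$. The necessity of the condition follows quickly from Gromov's theorem on amenable covers, and the content of Theorem \ref{thm:A} is its sufficiency. The theorem identifies the image of the comparison map from bounded to ordinary cohomology. It says nothing about the kernel, which is in general infinite-dimensional already in degree two \cite{BF}.

Mineyev \cite{Mineyev} proved that on a hyperbolic group every class of degree at least two is bounded. Mapping class groups contain many product subgroups, and on a product of two groups the cross product of two non-zero classes of degree one is never bounded, because it is non-zero on a torus. Our proof shows, roughly, that for classes coming from $\Mbar_{g,n}$ this kind of obstruction is the only one. It is absent because $H_1(\Mbar_{g,n};\R)=0$ for all $g$ and $n$.

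The argument is an induction on the complexity of the surface. Its geometric half, in \S\ref{sec:curves} and \S\ref{sec:iso}, pushes chains of the mapping class group into a complex made of the chains of simpler surfaces and, in each degree, finitely many further orbits of cells. This can be done with bounded norm in all degrees except one. Its algebraic half, in \S\ref{sec:main}, provides cocycles which are strictly compatible with cutting a surface into pieces. These come from the formality theorem of Guill\'en Santos, Navarro, Pascual and Roig \cite{GNPR}.

\subsection{Stable classes and Morita's problem}

For an oriented surface bundle $\pi:E\to B$ with vertical Euler class $e$, put $\kappa_i=\pi_!(e^{i+1})\in H^{2i}(B)$. By the theorem of Madsen and Weiss \cite{MW} and Harer stability \cite{Harer}, these classes generate $H^*(\Gamma_g;\R)$ in a range of degrees tending to infinity with $g$. Galatius and Randal-Williams \cite{GRW} obtain the Madsen--Weiss theorem, and its analogues for many other tangential structures, by group completing a monoid of moduli spaces.

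For odd $i$ the class $\kappa_i$ is pulled back from $\mathrm{Sp}(2g,\Z)$, so it is bounded by Gromov's theorem on flat bundles \cite{Gromov}. Morita \cite{Morita88} raised the problem of whether all the $\kappa_i$ are bounded, and proved as evidence that they vanish on amenable subgroups. As far as we know the problem has remained open, already for $\kappa_2$. The $\kappa_i$ extend to $\Mbar_g$ \cite{Mumford}, so Theorem \ref{thm:A} solves it. That proof gives no useful dependence on the genus, and we supply a second one which does.

\begin{MainThm}\label{thm:B}
For each $i\ge1$ there are constants $c_i,C_i>0$ such that the class $\kappa_i\in H^{2i}(\Gamma_g;\R)$ satisfies $\|\kappa_i\|\le C_i\,g^2$ for all $g\ge2$, and $\|\kappa_i\|\ge c_i\,g$ for all sufficiently large $g$.
\end{MainThm}

The point here is that the even classes are also detected by signatures, namely those of a bundle of Atiyah--Kodaira $4$-manifolds associated to the surface bundle. For odd $i$ the proof gives a linear upper bound. We have not determined the true rate of growth for even $i$.

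\section{Curves and markings}\label{sec:curves}

\subsection{Definitions}

A \emph{surface} is a closed connected oriented surface of genus $g$ with $n$ points removed, where $2g-2+n>0$. Its \emph{complexity} is $3g-3+n$. In this section and the next we fix a surface $Y$ of positive complexity, and write $G$ for its mapping class group, which is allowed to permute the punctures. A quantity is called \emph{bounded}, or $O(1)$, if it is bounded in terms of $Y$ and the parameters named in the statement at hand.

A \emph{curve} is an isotopy class of essential non-peripheral simple closed curves, and a \emph{multicurve} is a set of disjoint curves. A \emph{domain} is an isotopy class of connected essential subsurfaces other than pairs of pants. This includes $Y$ itself and the annulus around any curve. Each domain $W$ has a curve graph $\cC(W)$, and these graphs are uniformly hyperbolic \cite{MM1,MM2}. (In complexity one we use the Farey graph.) A curve \emph{cuts} $W$ if its subsurface projection $\pi_W$ to $\cC(W)$ is non-empty. We write $d_W(x,y)$ for the diameter of $\pi_W(x)\cup\pi_W(y)$, and $d_W(x,F)=\min_{y\in F}d_W(x,y)$ for a finite set $F$.

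Fix a marking $\mu_0$ of $Y$ and one of its curves $\gamma_0$. Projections and intersection numbers of an element $h\in G$ are those of the marking $h\mu_0$. The distance $d$, the geodesics $[x,y]$ and the Gromov products $(x|y)_v$ are those of $\cC(Y)$, with $h$ placed at $h\gamma_0$. For a finite set $F\subset G$, let $\hull_W(F)$ be the union of the geodesics of $\cC(W)$ between points of $\pi_W(F)$.

We use the following known facts, in which $M$ is a constant.

\begin{enumerate}[(C1)]
\item Curves with bounded intersection number are at bounded distance in every domain which they both cut. Conversely, if $d_W(\gamma,h)\le K$ for all $W$ cut by $\gamma$, then $i(\gamma,h)$ is bounded in terms of $K$. See \cite{MM2} and \cite[\S3]{BKMM}.
\item If $Z\subsetneq W$ and $d_Z(x,y)>M$, then every geodesic of $\cC(W)$ from $\pi_W(x)$ to $\pi_W(y)$ passes within $M$ of $\partial Z$ \cite[Theorem 3.1]{MM2}.
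\item If $Z$ and $W$ \emph{overlap}, that is, are neither disjoint nor nested, then for each $h\in G$ one of $d_Z(h,\partial W)$ and $d_W(h,\partial Z)$ is at most $M$ \cite{Behrstock}.
\item For a finite non-empty $F\subset G$ there is a map $p_F:G\to G$ which is coarsely Lipschitz for the word metric, and such that for every $W$ the projection $\pi_W(p_F(h))$ is at bounded distance from a point of $\hull_W(F)$ nearest to $\pi_W(h)$. The constants depend only on $|F|$. See \cite[\S5]{BKMM} or \cite{BHS}.
\item Given $k$ and $l$, every sufficiently large set of curves contains $k$ curves which cut a common domain $W$ and have pairwise $d_W$-distances greater than $l$. The required size depends only on $k$, $l$ and $Y$ \cite{Watanabe}.
\end{enumerate}

\subsection{Extremal curves}

The graph $\cC(Y)$ is not locally finite. The following curves will serve as a locally finite substitute. They are modelled on Bowditch's slices of tight geodesics \cite{Bowditch} and Watanabe's weak tight geodesics \cite{Watanabe}.

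\begin{definition}
A curve $\gamma$ is \emph{$K$-extremal} for a finite set $F\subset G$ if $d_W(\gamma,F)\le K$ for every domain $W\ne Y$ which is cut by $\gamma$.
\end{definition}

\begin{lemma}\label{lem:extremal}
\leavevmode
\begin{enumerate}[(i)]
\item The number of $K$-extremal curves for $F$ in a ball of radius $r$ of $\cC(Y)$ is bounded in terms of $K$, $r$ and $|F|$.
\item There is a $K$, depending only on $|F|$, such that for each $h\in p_F(G)$ there is a $K$-extremal curve $\gamma$ with $i(\gamma,h)\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each domain, including $Y$, the projections of the curves in (i) lie in at most $|F|$ sets of bounded diameter. So (i) follows from (C5) with $k=|F|+1$.

In (ii), the projection of $h$ to every $W$ is within a bounded distance $\theta$ of $\hull_W(F)$. Choose $K_0$ large compared with $\theta$ and $M$. If $d_W(h,F)\le K_0$ for all $W\ne Y$, take $\gamma=h\gamma_0$. Otherwise let $Z$ be maximal among the domains other than $Y$ with $d_Z(h,F)>K_0$, and let $\gamma$ be a curve of $\partial Z$. Let $W$ be cut by $\gamma$. We claim that $d_W(\gamma,h)$ is bounded, and that $d_W(\gamma,F)$ is bounded if $W\neq Y$. By (C1) this proves (ii). The domain $W$ either overlaps $Z$ or strictly contains it.

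Suppose that $W$ overlaps $Z$. In $\cC(Z)$ the element $h$ is near a geodesic between two elements of $F$ and far from both of them. These two elements are therefore far apart, and one of them is far from $\partial W$. By (C3) that one is near $\gamma$ in $\cC(W)$, so $d_W(\gamma,F)$ is bounded. If $d_Z(h,\partial W)>M$, then (C3) also bounds $d_W(\gamma,h)$. If not, all of $F$ is far from $\partial W$ in $\cC(Z)$, and so near $\gamma$ in $\cC(W)$. Then $\hull_W(F)$ is near $\gamma$, and hence so is $h$.

Suppose that $W\supsetneq Z$. By (C2), $\gamma$ is near the geodesic of $\cC(W)$ from $h$ to each element of $F$. As $h$ is near a geodesic between two elements of $F$, this bounds $d_W(\gamma,h)$. If $W\ne Y$, then $d_W(h,F)\le K_0$ by the maximality of $Z$, so $d_W(\gamma,F)$ is bounded too.
\end{proof}

\subsection{Weights along a geodesic}

Extremal curves change abruptly when $F$ is varied. We now smooth out this dependence.

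\begin{proposition}\label{prop:weights}
There are constants $\Delta,C,\varepsilon>0$ and finitely supported functions $m_{x,y}=m_{y,x}:G\to[0,\infty)$, depending equivariantly on $x,y\in G$, with the following properties.
\begin{enumerate}[(i)]
\item The function $m_{x,y}$ is supported within $\Delta$ of any geodesic $[x,y]$, and each point of the geodesic is within $\Delta$ of an element of mass at least $1$. Each ball of radius $r$ has mass at most $C(r+1)$.
\item For $r\ge0$, the restriction of $m_{x,y}-m_{x,z}$ to the ball of radius $(y|z)_x-r$ about $x$ has $\ell^1$-norm at most $Ce^{-\varepsilon r}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $a,b\in G$, let $T(a,b)$ be the set of curves which are $K$-extremal for $\{a,b\}$ and lie within $K$ of a geodesic $[a,b]$. We fix $K$ so large that each point of such a geodesic is within $K$ of $T(a,b)$. To see that this is possible, apply $p_{\{a,b\}}$ to an element of $G$ near the given point, and use Lemma \ref{lem:extremal}(ii).

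We claim that for suitable constants $D$ and $K'$, if
\begin{equation}\label{eq:directions}
\gamma\in T(a,b),\qquad (a|x)_\gamma\ge D,\qquad (b|y)_\gamma\ge D,
\end{equation}
then $\gamma$ is within $K'$ of $[x,y]$ and is $K'$-extremal for $\{x,y\}$. Since $(a|b)_\gamma\le K$, hyperbolicity bounds $(x|y)_\gamma$ independently of $D$ once $D$ is large, which gives the first assertion. For the second, let $W\ne Y$ be cut by $\gamma$, and suppose that $d_W(\gamma,x)$ and $d_W(\gamma,y)$ both exceed $M$. By (C2), $\partial W$ is near both $[\gamma,x]$ and $[\gamma,y]$, and so is near $\gamma$. For large $D$ it is therefore more than $M$ away from $[a,x]$ and $[b,y]$. By (C2) again, $d_W(a,x)$ and $d_W(b,y)$ are at most $M$, so $d_W(\gamma,\{x,y\})\le K+M$. This proves the claim.

For small $\varepsilon>0$, the usual construction of a visual metric (see \cite[\S5]{Vaisala}) gives symmetric functions $\rho_\gamma$ on pairs of points of $\cC(Y)$, depending equivariantly on $\gamma$, which satisfy the triangle inequality and
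\[
\tfrac12e^{-\varepsilon(x|y)_\gamma}\le\rho_\gamma(x,y)\le e^{-\varepsilon(x|y)_\gamma}.
\]
Choose a Lipschitz function $\chi:[0,\infty)\to[0,1]$ which equals $1$ near $0$ and vanishes on $[\tfrac12e^{-\varepsilon D},\infty)$. Put
\[
w_{x,y}(\gamma)=\sup\big\{\chi\big(\rho_\gamma(a,x)+\rho_\gamma(b,y)\big)\ :\ \gamma\in T(a,b)\big\},
\]
with $\sup\emptyset=0$. If $w_{x,y}(\gamma)>0$, then \eqref{eq:directions} holds for some $a$ and $b$. Thus $w_{x,y}$ is supported near $[x,y]$, and by Lemma \ref{lem:extremal}(i) its support has boundedly many elements in each ball of radius one. Taking $(a,b)=(x,y)$ shows that $w_{x,y}(\gamma)=1$ for all $\gamma\in T(x,y)$ outside bounded neighbourhoods of $x$ and $y$. Finally,
\begin{equation}\label{eq:lipschitz}
|w_{x,y}(\gamma)-w_{x,z}(\gamma)|\le C\rho_\gamma(y,z)\le Ce^{-\varepsilon((y|z)_x-d(x,\gamma))}.
\end{equation}

It remains to move these weights from curves to $G$. Two curves at distance at least $3$ fill $Y$, so their common stabiliser is finite, of bounded order. We can therefore choose, equivariantly in such a pair $(\gamma,\gamma')$, an orbit of this stabiliser in $G$ at bounded distance from $\gamma$. Let $\nu(\gamma,\gamma')$ be the indicator function of that orbit. For a sufficiently large constant $L$, set
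\[
m_{x,y}=\delta_x+\delta_y+\sum_{3\le d(\gamma,\gamma')\le L}w_{x,y}(\gamma)\,w_{x,y}(\gamma')\,\nu(\gamma,\gamma').
\]
Property (i) follows from the properties of $w_{x,y}$. Property (ii) follows by summing \eqref{eq:lipschitz}, as there are boundedly many curves of non-zero weight at each distance from $x$.
\end{proof}

\section{Isoperimetric inequalities}\label{sec:iso}

\subsection{Based complexes}

A \emph{based complex} is a non-negatively graded chain complex of real vector spaces with a basis, whose elements we call cells. We require that sending each $0$-cell to $1$ be an augmentation, and that the differential be bounded for the $\ell^1$-norm. A map is called bounded if it is bounded in each degree. Chain maps between based complexes preserve augmentations, and $0$-cycles are required to have augmentation zero.

A based complex is \emph{uniformly acyclic} if its augmented complex has a bounded contraction. Equivalently, for every $k$ there is a $C$ such that each $k$-cycle $z$ bounds a chain of norm at most $C\|z\|$. This property passes to finite tensor products.

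A based complex lies \emph{over $\cC(Y)$} if each cell is assigned a curve, its location, and in each degree the differential moves locations by a bounded distance. A map between such complexes is \emph{controlled} if it is bounded and has this same property. When $G$ acts, we require that it permute the cells up to sign, and that the locations be equivariant up to a bounded error in each degree. An equivariant map out of a complex with finitely many orbits of cells in each degree is automatically controlled.

\begin{definition}
A based complex over $\cC(Y)$ is \emph{locally fillable} if for all $k$ and $N$ there is an $N'$ such that every $k$-cycle $z$ located in a ball of radius $N$ bounds a chain of norm at most $N'\|z\|$ located in the concentric ball of radius $N'$.
\end{definition}

This property is invariant under controlled chain homotopy equivalence. We first show that it has global consequences, and then verify it for the complexes we need.

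\subsection{Straightening}

\begin{theorem}\label{thm:straighten}
Let $X$ be a locally fillable based $G$-complex over $\cC(Y)$, and let $o$ be a $0$-cell.
\begin{enumerate}[(i)]
\item For each $k\ge1$ there is a $C$ such that every $k$-cycle $z$ of $X$ bounds a chain of norm at most $C\|z\|$.
\item There are $1$-chains $e(h,a)$, depending equivariantly on $h\in G$ and a $0$-cell $a$, with $\partial e(h,a)=a-ho$ and the following property. If $L:X_0\to X_1$ is the linear map $a\mapsto e(1,a)$, then $L\partial:X_1\to X_1$ is bounded, and the chains $e(h,a)-L(a-ho)$ have uniformly bounded norm.
\end{enumerate}
\end{theorem}

Part (ii) plays the role of Mineyev's bicombing with triangles of bounded area \cite{Mineyev}. Both parts will come from one family of probability measures, which moves from $x$ to $y$ along the weights of Proposition \ref{prop:weights}.

Fix $x,y\in G$. Write $m=m_{x,y}$, let $T$ be its total mass, and let $M_{x,y}(r)$ be the mass of the ball of radius $r$ about $x$. By Proposition \ref{prop:weights}(i), $M_{x,y}$ is a quasi-isometry from $[0,d(x,y)]$ to $[0,T]$, with uniform constants. For $u,v\in G$ let $\ell(u,v)=\frac12$ if $d(u,v)\le4\Delta$. Otherwise let $\ell(u,v)$ be $1$ if $d(x,u)<d(x,v)$, and $0$ if not. Define
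\[
t(v)=\sum_um(u)\,\ell(u,v)=M_{x,y}(d(x,v))+O(1).
\]
Two points of the support of $m$ which are more than $4\Delta$ apart are ordered in opposite ways by their distances from $x$ and from $y$. So on this support, exchanging $x$ and $y$ replaces $t$ by $T-t$.

There is a constant $b$ such that each $s\in[0,T]$ is within $b-1$ of $t(v)$ for some $v$ of mass at least $1$. For such $s$, the function
\begin{equation}\label{eq:bump}
v\longmapsto m(v)\max(0,\,b-|t(v)-s|)
\end{equation}
has total mass at least $1$. Let $\mu_s(x,y)\in\R[G]$ be its normalisation to a probability measure. Put $\mu_s(x,y)=x$ for $s<0$ and $\mu_s(x,y)=y$ for $s>T$. These measures are equivariant in $(x,y)$, they satisfy $\mu_s(y,x)=\mu_{T-s}(x,y)$, and the supports of $\mu_s$ and $\mu_{s+1}$ together have bounded diameter.

\begin{lemma}\label{lem:merge}
Let $p=(y|z)_x$ and $s_0=M_{x,y}(p)$. Then $M_{x,z}(r)=M_{x,y}(r)+O(1)$ for $r\le p$, and
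\[
\int_{-\infty}^{s_0}\|\mu_s(x,y)-\mu_s(x,z)\|\,ds=O(1).
\]
\end{lemma}

\begin{proof}
The first statement follows from the case $r=0$ of Proposition \ref{prop:weights}(ii). The integrand vanishes for $s<0$ and is at most $2$, so it is enough to consider $s\geq0$ with $s_0-s$ larger than a constant. Then both measures are given by \eqref{eq:bump}. They are supported in an annulus of bounded width about $x$, of outer radius $p-r$, where $r$ is at least a fixed positive multiple of $s_0-s$.

The function $\ell$ depends only on $x$. For $v$ in the annulus, only elements $u$ with $d(x,u)\le p-r+4\Delta$ contribute to $t(v)$. So on the annulus the two functions $t$, as well as the two functions $m$, differ by $O(e^{-\varepsilon r})$. The annulus has bounded mass, so the same estimate holds in $\ell^1$ for the functions \eqref{eq:bump}, and hence for their normalisations. Thus the integrand decays exponentially in $s_0-s$.
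\end{proof}

Let $\Lambda$ be the complex of alternating chains on the set $G$, so that $\Lambda_k$ is the $(k+1)$st exterior power of $\R[G]$. Its $\ell^1$-norm is submultiplicative. Let $\Lambda^R$ be the subcomplex spanned by the simplices of $d$-diameter at most $R$. It lies over $\cC(Y)$, with each simplex located at one of its vertices.

\begin{proposition}\label{prop:rips}
\leavevmode
\begin{enumerate}[(i)]
\item Given $k\ge1$ and $R$, there are $R'$ and $C$ such that every $k$-cycle $z$ of $\Lambda^R$ bounds a chain of $\Lambda^{R'}$ of norm at most $C\|z\|$.
\item For some $R$ there are $1$-chains $q(x,y)$ of $\Lambda^R$, equivariant in $x,y\in G$, with $\partial q(x,y)=y-x$, with $\|q(x,y)\|=O(d(x,y)+1)$, and with
\[
\|q(x,y)+q(y,z)-q(x,z)\|=O(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), write $\mu_s(v)=\mu_s(1,v)$. Applying $\mu_s$ to each vertex defines a chain map $\Lambda\to\Lambda$. On any given simplex of positive dimension it is zero for $s<0$ and the identity for large $s$. Choose a total order on $G$, and integrate the prism homotopies between the maps $\mu_s$ and $\mu_{s+1}$:
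\[
H(v_0\wedge\dots\wedge v_k)=\int_\R\sum_{i=0}^k(-1)^i\mu_s(v_0)\wedge\dots\wedge\mu_s(v_i)\wedge\mu_{s+1}(v_i)\wedge\dots\wedge\mu_{s+1}(v_k)\,ds.
\]
The integrand has compact support and takes values in a finite-dimensional space. We have $\partial H+H\partial=\mathrm{id}$ in positive degrees.

Suppose that the simplex has diameter at most $R$. The geodesics $[1,v_i]$ then stay close together, and by Lemma \ref{lem:merge} the functions $M_{1,v_i}$ differ by a bounded amount. So $H(\Lambda^R)\subset\Lambda^{R'}$ for some $R'$. If $k\ge1$, each term contains a factor $\mu_u(v_0)\wedge\mu_u(v_1)$ with $u=s$ or $u=s+1$, and so has norm at most $\|\mu_u(v_0)-\mu_u(v_1)\|$. By Lemma \ref{lem:merge} the integral of this up to $s_0$ is bounded. The integrand defining $H$ vanishes beyond $s_0+O(1)$, because $(v_0|v_1)_1\ge d(1,v_0)-R$. Hence $H$ is bounded on $\Lambda^R_k$.

For (ii), put
\[
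q(x,y)=\int_\R\mu_s(x,y)\wedge\mu_{s+1}(x,y)\,ds.
\]
This chain has boundary $y-x$ and norm at most $T+1$, and $q(y,x)=-q(x,y)$. Let $q_x(y,z)$ be the part of the integral with $s\le M_{x,y}((y|z)_x)$. Since $(y|z)_x+(x|z)_y=d(x,y)$, we have
\[
q(x,y)=q_x(y,z)-q_y(x,z)+O(1).
\]
Lemma \ref{lem:merge} gives $q_x(y,z)=q_x(z,y)+O(1)$. So the six terms of $q(x,y)+q(y,z)+q(z,x)$ cancel in pairs, up to a bounded error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:straighten}]
We construct an equivariant chain map $\iota:\Lambda\to X$ with $\iota(h)=ho$ which is controlled on each $\Lambda^R$. Proceed by induction on the dimension, and let $\tau$ represent an orbit of simplices. The norm of the cycle $\iota(\partial\tau)$, and its distance from $\tau$, are bounded in terms of the dimension and diameter of $\tau$. Fill it using local fillability, and average the filling, with signs, over the finite stabiliser of $\tau$.

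In the other direction, choose an element $h_x\in G$ near each cell $x$ of $X$. Put $j(x)=h_x$ for a $0$-cell, and $j(x)=h_x\wedge j(\partial x)$ otherwise. This is a chain map, which in each degree is a controlled map into some $\Lambda^R$. Local fillability gives, cell by cell, a controlled homotopy from $\iota j$ to the identity. Now (i) follows from Proposition \ref{prop:rips}(i).

For (ii), choose $1$-chains $c_a$ of bounded norm with $\partial c_a=a-\iota j(a)$, and set
\[
e(1,a)=\iota q(1,j(a))+c_a,\qquad e(h,a)=h\cdot e(1,h^{-1}a).
\]
By Proposition \ref{prop:rips}(ii), moving $x$ or $y$ a bounded distance changes $q(x,y)$ by a bounded amount. For a $1$-cell $x$, the chain $\partial x$ has bounded norm, bounded diameter and augmentation zero, so $L\partial x$ is bounded. Moreover $h\,j(h^{-1}a)$ is near $j(a)$, and $j(ho)$ is near $h$. Hence
\[
e(h,a)-L(a-ho)=\iota\big(q(h,j(a))-q(1,j(a))+q(1,h)\big)+O(1)=O(1).\qedhere
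\]
\end{proof}

\subsection{Local fillings}

Let $\cD$ be the poset of non-empty multicurves of $Y$, and let $C_*(\cD)$ be its normalised chain complex. This lies over $\cC(Y)$ in the evident way. When a free orbit of cells $\{hx\}_{h\in G}$ is attached to a complex over $\cC(Y)$, we locate $hx$ at $h$.

\begin{theorem}\label{thm:local}
Let $K$ be an acyclic based $G$-complex obtained from $C_*(\cD)$ by attaching finitely many free orbits of cells in each degree. Then $K$ is locally fillable.
\end{theorem}

Let $\cT$ be the Teichm\"uller space of $Y$. We use Wolpert's theorems that any two of its points are joined by a unique Weil--Petersson geodesic, and that the length function $\ell_\gamma$ of each curve is convex along such geodesics \cite{Wolpert}. For a set $S$ of curves, let $\cN_R[S]$ be the nerve of the family of convex open sets $\{\ell_\gamma<R\}$, $\gamma\in S$. It is homotopy equivalent to their union $U_R(S)$, naturally in $R$ and $S$. When $S$ consists of all curves we write $\cN_R$. By the collar lemma, $\cN_R$ has finitely many orbits of simplices in each dimension. The union $\cN_\infty$ of the $\cN_R$ is the full simplex on the set of curves.

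\begin{lemma}\label{lem:nerve}
Given $R$ and $N$, there are $R'$ and $N'$ with the following property. Every non-empty set $S$ of curves of cardinality and diameter at most $N$ is contained in a set $S'$ of cardinality and diameter at most $N'$ such that $\cN_R[S]\to\cN_{R'}[S']$ is null-homotopic.
\end{lemma}

\begin{proof}
For each $\gamma\in S$ choose an element of $G$ having bounded intersection number with $\gamma$, and let $F$ be the set of these elements. Let $S'$ consist of $S$ and the curves which Lemma \ref{lem:extremal}(ii) provides for the elements of $p_F(G)$. These curves lie near the bounded set $\hull_Y(F)$, so $S'$ has bounded diameter. By Lemma \ref{lem:extremal}(i) it has bounded cardinality.

Suppose that $\gamma\in S$ and that $i(\gamma,h)$ is bounded. In each domain $W$ cut by $\gamma$, the element $h$ is then near $\gamma$, and so near $\hull_W(F)$. By (C4), $p_F(h)$ is also near $\gamma$ in $W$. Hence $i(\gamma,p_F(h))$ is bounded, by (C1).

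Taking short markings gives a function $h:\cT\to G$ with two standard properties (see \cite{Keen} for the underlying rough fundamental domain). Each point has a neighbourhood on which $h$ has uniformly bounded diameter in the word metric, and $i(\gamma,h(y))$ is bounded in terms of $\ell_\gamma(y)$. Triangulate $\cT$ so finely that each simplex lies in such a neighbourhood, and that on each simplex the functions $\ell_\gamma$, $\gamma\in S$, vary by a factor of at most $2$.

Fix $y_0\in\cT$. Define $\Theta:\cT\to\cT$ on vertices by $\Theta(y)=p_F(h(y))\,y_0$, and extend it over the simplices by iterated geodesic coning, using an ordering of the vertices. By convexity, the maximum of $\ell_\gamma\circ\Theta$ on a simplex is attained at a vertex $y$, where it is comparable to $i(\gamma,p_F(h(y)))$. As $p_F$ is coarsely Lipschitz, for each simplex there is a single curve of $S'$ for which this is bounded at all vertices. Thus $\Theta(\cT)\subset U_{R'}(S')$ for a bounded $R'$.

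By the second paragraph we may also assume that $\Theta$ maps $\{\ell_\gamma<R\}$ into $\{\ell_\gamma<R'\}$ for each $\gamma\in S$. So the geodesic homotopy deforms the inclusion $U_R(S)\to U_{R'}(S')$ to the restriction of $\Theta$. This factors through the contractible space $\cT$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We first fill cycles of $\cN_R$ inside a larger $\cN_{R'}$. Fix a ball of radius $N$ with centre $\gamma_*$. For the simplices $\tau$ of $\cN_R$ located in this ball, we choose chains $c(\tau)$ with $\partial c(\tau)=\tau-c(\partial\tau)$, by induction on the dimension and starting from $c(\emptyset)=\gamma_*$. By Lemma \ref{lem:nerve} we can take $c(\tau)$ in some $\cN_{R'}[S']$ with $\gamma_*\in S'$, where $R'$ and the cardinality and diameter of $S'$ are bounded in terms of $R$, $N$ and the dimension. We can also bound its norm, because there are only finitely many simplicial complexes with a given number of vertices. Every cycle $z$ in the ball is then the boundary of $c(z)$.

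It remains to show that $K$ is an equivariant chain homotopy retract of $C_*(\cN_\infty)$. Indeed, by the finiteness of the number of orbits, each $K_k$ is then mapped into some $C_k(\cN_R)$, the retraction is controlled on each $C_*(\cN_{R'})$, and the other map and the homotopy are controlled as well.

We use acyclic carriers. If a non-empty finite set $\tau$ of curves does not fill $Y$, let $\langle\tau\rangle$ be the set of curves which can be isotoped into the possibly disconnected subsurface filled by $\tau$. The boundary of this subsurface is a non-empty multicurve in $\langle\tau\rangle$ and is disjoint from every curve of $\langle\tau\rangle$. So the poset of multicurves contained in $\langle\tau\rangle$ is contractible. We take its chains as the carrier of $\tau$ in $K$, and the full simplex on $\langle\tau\rangle$ as the carrier in $C_*(\cN_\infty)$. If $\tau$ fills $Y$, the carriers are the whole complexes. A flag of multicurves has the carriers of its largest member, and a free cell of $K$ has the whole complexes as carriers.

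These carriers are acyclic and equivariant, and they are monotone since $\tau'\subset\langle\tau\rangle$ implies $\langle\tau'\rangle\subset\langle\tau\rangle$. The stabiliser of any cell acts on its carriers through a finite group, because $\tau$ determines a mapping class of the subsurface it fills up to finitely many choices and boundary twists. So at each step of the acyclic carrier theorem we may average over the stabiliser. This gives equivariant chain maps in both directions, and an equivariant homotopy from their composite to the identity of $K$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{Systems of chain complexes}

We now consider all surfaces at once.

\begin{definition}
A \emph{system} $A$ assigns to each surface $Y$ a $\Z$-graded real chain complex $A(Y)$, functorially for isotopy classes of orientation-preserving diffeomorphisms. It also assigns to each multicurve $\sigma$ of $Y$ a chain map
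\[
A(Y-\sigma):=\bigotimes_{Z\in\pi_0(Y-\sigma)}A(Z)\longrightarrow A(Y).
\]
These maps are natural in $(Y,\sigma)$ and compatible with cutting in stages.
\end{definition}

The constant system $\R$ is an example. So is any differential graded modular operad \cite{GK}: evaluate it on the genus and the set of punctures of $Y$, and on the dual graph of $\sigma$. Pure mapping classes act trivially on such a system. In particular we have the systems $C_*(\Mbar)$ and $\cH=H_*(\Mbar)$ of real singular chains and homology groups of the spaces of stable curves, the second with zero differential.

The singular chains of the augmented Teichm\"uller spaces form a further system $C_*(\Tbar)$, which maps to $C_*(\Mbar)$. These spaces are $\mathrm{CAT}(0)$ \cite{Wolpert}, so the augmentation $C_*(\Tbar)\to\R$ is a quasi-isomorphism.

We need two facts about the spaces of stable curves. The first is that
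\begin{equation}\label{eq:H1}
H_1(\Mbar_{g,n};\R)=0\qquad\text{for all $g$ and $n$};
\end{equation}
see \cite{AC}. The second is the main theorem of \cite{GNPR}: the modular operads $C_*(\Mbar)$ and $\cH$ are connected by a zig-zag of quasi-isomorphisms.

\begin{proposition}\label{prop:formal}
There is a system $Q$, with a quasi-isomorphism $Q\to\R$ and a map of systems $\varphi:Q\to\cH$, having the following property. Let $Y$ have genus $g$ and $n$ punctures, and let $\beta$ be an equivariant chain map over $\R$ from a free $\Gamma_g^n$-resolution of $\R$ to $Q(Y)$. Then $\varphi\beta$ induces the natural map $H_*(\Gamma_g^n;\R)\to H_*(\Mbar_{g,n};\R)$, followed by an automorphism of the target.
\end{proposition}

\begin{proof}
The map $\beta$ is unique up to equivariant homotopy, and the map of systems $C_*(\Tbar)\to C_*(\Mbar)$ has the corresponding property. We carry it along the zig-zag. Suppose that $Q\to\cO$ has been constructed. If the next quasi-isomorphism is $\cO\to\cO'$, we compose with it. If it is $\cO'\to\cO$, we replace $Q$ by the homotopy pullback
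\[
Q'=Q\times_{\cO}\big(\cO\otimes\R[u,du]\big)\times_{\cO}\cO',
\]
formed using evaluation at $u=0$ and $u=1$. This is a system because the algebra $\R[u,du]$ of polynomial forms is graded commutative. The projection $Q'\to Q$ is a quasi-isomorphism, and the two maps $Q'(Y)\to\cO(Y)$ are equivariantly homotopic. So $Q'\to\cO'$ again has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

The heart of the proof is the following statement. Each $\cH(Y)$ is finite-dimensional and is acted on through a finite group, and we give it any invariant norm.

\begin{theorem}\label{thm:induction}
There is a system $A$ of uniformly acyclic based complexes, whose cells are permuted up to sign by diffeomorphisms, and a map of systems $f:A\to Q$ over $\R$, such that $\varphi f:A(Y)\to\cH(Y)$ is bounded for every $Y$.
\end{theorem}

\begin{proof}
We construct $A$ and $f$ by induction on the complexity. As a graded vector space, $A(Y)$ will have the form
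\begin{equation}\label{eq:free}
A(Y)=\bigoplus_\sigma V(Y-\sigma),\qquad V(Y-\sigma)=\bigotimes_{Z\in\pi_0(Y-\sigma)}V(Z).
\end{equation}
Here $\sigma$ runs over all multicurves, including the empty one, and $V(Z)$ has a basis which is freely permuted by the mapping class group of $Z$. The structure maps will be the inclusions of the subcomplexes $A(Y-\sigma)=\bigoplus_{\tau\supset\sigma}V(Y-\tau)$.

It is enough to treat one surface $Y$ of each type, equivariantly for its mapping class group $G$. If $Y$ is a pair of pants then $G$ is finite, and we take $A(Y)$ to be the bar resolution and $f$ to be any equivariant chain map over $\R$. So let $Y$ have positive complexity.

\textbf{Step 1.} Let $A^\partial$ be the part of \eqref{eq:free} with $\sigma\ne\emptyset$. This complex and the map $f:A^\partial\to Q(Y)$ are determined by the surfaces of lower complexity. On $A(Y-\sigma)$, the map $\varphi f$ is the tensor product of the maps $A(Z)\to\cH(Z)$ followed by a structure map of $\cH$. There are finitely many orbits of multicurves, so $\varphi f$ is bounded on $A^\partial$. For the same reason the complexes $A(Y-\sigma)$ are uniformly acyclic with constants independent of $\sigma$. We locate the cells of $V(Y-\sigma)$ at a curve of $\sigma$.

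We claim that there is an equivariant chain map $p:A^\partial\to C_*(\cD)$ which is a controlled homotopy equivalence. The subposet $\cD_{\geq\sigma}$ has a least element, so its chains have a canonical contraction. For a cell $x$ of $V(Y-\sigma)$, define $p(x)$ to be $\sigma$ in degree zero, and otherwise to be the result of applying this contraction to $p(\partial x)$. Then $p$ maps $A(Y-\sigma)$ to $C_*(\cD_{\ge\sigma})$. Uniform acyclicity gives a bounded chain map in the other direction which sends a flag with least member $\sigma$ into $A(Y-\sigma)$. It also gives bounded homotopies from the two composites to the identity which preserve these subcomplexes. All these subcomplexes have bounded diameter, which proves the claim.

\textbf{Step 2.} Stabilisers of multicurves are of type $FP_\infty$, so the augmented complex of $\cD$ is a finite complex of $\R[G]$-modules of type $FP_\infty$. It is therefore quasi-isomorphic to a complex of finitely generated free modules. As $p$ is an equivariant quasi-isomorphism, we can make $A^\partial$ acyclic by attaching finitely many free orbits of cells in each positive degree. Call the result $X$. The map $f$ extends equivariantly to $X$, since $Q(Y)\to\R$ is a quasi-isomorphism. Only finitely many orbits have been added in each degree, so $\varphi f$ is bounded on $X$.

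Composing the attaching maps with $p$ attaches the same cells to $C_*(\cD)$, giving a complex $K$. The induced map $X\to K$ is again a controlled homotopy equivalence, since it is one on a degreewise split subcomplex and is the identity on the quotient. By Theorem \ref{thm:local}, $X$ is locally fillable, so Theorem \ref{thm:straighten} applies to it.

\textbf{Step 3.} We now enlarge $X$ to $A(Y)$, and at the same time define an equivariant retraction $r:A(Y)\to X$. First attach a $1$-cell $[h,a]$ with boundary $a-ho$, for each $h\in G$ and each $0$-cell $a$. Put $r[h,a]=e(h,a)$. By Theorem \ref{thm:straighten}(ii), the map $r-L\partial$ is bounded on $1$-chains. In particular $r$ is bounded on $1$-cycles.

Next, for $k=1,2,\dots$ in turn, and for each $k$-cycle $z$ of norm at most $1$, attach a free orbit of $(k+1)$-cells generated by a cell with boundary $z$. The cycle $r(z)$ has bounded norm. By Theorem \ref{thm:straighten}(i) it bounds a chain of $X$ of bounded norm, and we let $r$ send the new cell to that chain.

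The resulting complex $A(Y)$ has the form \eqref{eq:free}, and it is uniformly acyclic by construction. The retraction $r$ is bounded in every degree except $1$. Extend $f$ to $A(Y)$ as $f\circ r$. Then $\varphi f$ is bounded in every degree except possibly $1$, and in degree $1$ it is zero by \eqref{eq:H1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $Y$ have genus $g$ and $n$ punctures. As $A(Y)$ is uniformly acyclic and the bar resolution of $\Gamma_g^n$ is free, there is a bounded equivariant chain map $\beta$ from the bar resolution to $A(Y)$. For each linear form $\alpha$ on $H_k(\Mbar_{g,n};\R)$, the composite $\alpha\circ\varphi f\beta$ is a bounded invariant cocycle. By Proposition \ref{prop:formal}, these cocycles represent exactly the classes restricted from $\Mbar_{g,n}$.

For the converse we use Gromov's theorem on amenable covers \cite{Gromov}, in the form of \cite[Theorem 1.1]{LS}. Suppose that a connected CW complex has an open cover whose members have amenable image on fundamental groups, and whose non-empty finite intersections are connected. Then every bounded class is pulled back from the nerve of the cover.

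In an orbifold chart of $\Mbar_{g,n}$, the boundary is a union of coordinate hyperplanes in a polydisc. So the complement of the boundary in such a chart has virtually abelian orbifold fundamental group. Triangulate $\Mbar_{g,n}$ so finely that the open star of each vertex lies in a chart, and pull these stars back to the classifying space $E\Gamma_g^n\times_{\Gamma_g^n}\cT$. The non-empty intersections are connected, because the boundary does not disconnect any connected open set. The nerve is $\Mbar_{g,n}$, and the nerve map is homotopic to the natural one.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

This section does not depend on Theorem \ref{thm:A}. We apply the construction of Atiyah \cite{Atiyah} and Kodaira \cite{Kodaira} to each fibre of a surface bundle. Write $S$ for the closed surface of genus $g$.

\begin{lemma}\label{lem:cover}
There is a central extension $\widetilde\Gamma$, by $\Z/2$, of a finite index subgroup of $\Gamma_g$, with the following property. The surface bundle $E\to B\widetilde\Gamma$ has a finite covering $E'\to E$ such that the class dual to the preimage of the diagonal in $E'\times_{B\widetilde\Gamma}E'$ is divisible by $2$.
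\end{lemma}

\begin{proof}
The total space of the universal bundle has fundamental group $\Gamma_g^1$, which contains $\pi=\pi_1S$ as a normal subgroup. Let $N\subset\pi$ be the intersection of the kernels of all homomorphisms to the dihedral group of order $8$. An element of $\pi$ which is non-zero in $H_1(S;\Z/2)$ maps to a non-central element under some surjection to that group. So the kernel of $\Gamma_g^1\to\operatorname{Aut}(\pi/N)$ is a finite index subgroup whose intersection with $\pi$ maps trivially to $H_1(S;\Z/2)$.

This subgroup defines a covering $E'\to E$ over a finite cover of $B\Gamma_g$. Its fibre $S'\to S$ induces zero on $H^1(-;\Z/2)$, and therefore also on $H^2(-;\Z/2)$. By the K\"unneth theorem, the mod $2$ class of the preimage of the diagonal vanishes on the fibre $S'\times S'$. Its image in $H^1(-;H^1(S'\times S';\Z/2))$ in the Serre spectral sequence vanishes on a further finite cover of the base. It is then pulled back from a class in the second mod $2$ cohomology of the base, and we pass to the central extension which this class defines.
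\end{proof}

Norms of real classes are unchanged by restriction to a finite index subgroup, and by pullback along a surjection with finite kernel. So we may estimate $\|\kappa_i\|$ on $\widetilde\Gamma$.

We use the following theorem of Gaifullin \cite{Gaifullin}. For each $k$ there is a closed oriented stably parallelisable $k$-manifold $B_0$, the Tomei manifold, and a constant $c$, with this property: for every integral homology class $z$ of degree $k$ of a space, and every $\eta>0$, some positive multiple $rz$ is represented by an $m$-sheeted cover $B$ of $B_0$ with $m/r\le c\|z\|+\eta$.

Take $k=2i$. By \eqref{eq:duality}, the upper bound in Theorem \ref{thm:B} will follow if we prove that
\begin{equation}\label{eq:sheets}
|\langle\kappa_i,[B]\rangle|\le C\,g^2m
\end{equation}
for every map from such a cover $B$ to $B\widetilde\Gamma$, with $C$ depending only on $i$. The manifold $B$ has a cell structure with $O(m)$ cells. So the signature of a manifold which fibres over $B$ is $O(m)$ times the total Betti number of the fibre.

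Let $E$ and $E'$ now denote the pullbacks to $B$, made smooth. If $i$ is odd, the signature theorem gives $\sign(E)=\int_Ee/\tanh e$. This is a fixed non-zero multiple of $\langle\kappa_i,[B]\rangle$, which proves \eqref{eq:sheets} even with $g$ in place of $g^2$.

Suppose that $i$ is even. Let $D$ be the degree of $E'\to E$, let $U=E'\times_BE'$, and let $Z\subset U$ be the preimage of the diagonal, with dual class $\zeta$. By Lemma \ref{lem:cover} there is a complex line bundle $\cL$ on $U$ whose square has a section vanishing transversally along $Z$. The square roots of this section form a branched double cover $\widetilde U\to U$, which again fibres over $B$. It is cut out of the total space of $\cL$ by a section of $\cL^2$, so on $\widetilde U$ we have $T\widetilde U\oplus\cL^2\cong TU\oplus\cL$. As in \cite{Hirzebruch}, the signature theorem gives
\[
\sign(\widetilde U)=\int_UL(TU)\,\frac{\tanh \zeta}{\tanh(\zeta/2)}=\int_UL(TU)\big(2-\tanh \zeta\,\tanh(\zeta/2)\big).
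\]
The manifold $Z$ is a $D^2$-sheeted cover of $E$. On it, $\zeta$ restricts to $e$, and $L(TU)$ restricts to $(e/\tanh e)^2$. Therefore
\begin{equation}\label{eq:signature}
2\sign(U)-\sign(\widetilde U)=D^2\int_E\frac{e\tanh(e/2)}{\tanh e}=\frac{D^2}2\int_Ee\big(1+\tanh^2(e/2)\big).
\end{equation}
We have $\tanh^2=1-\tanh'$, and all the odd Taylor coefficients of $\tanh$ are non-zero. So the right-hand side of \eqref{eq:signature} is $D^2$ times a fixed non-zero multiple of $\langle\kappa_i,[B]\rangle$. For $i=2$ the multiple is $\frac18$.

The product $S\times S$ has a triangulation with $O(g^2)$ simplices in which the diagonal is a subcomplex. This lifts to triangulations of the fibres of $U$ and $\widetilde U$ with $O(D^2g^2)$ simplices. So the left-hand side of \eqref{eq:signature} is $O(D^2g^2m)$, and \eqref{eq:sheets} follows.

For the lower bound we use the pair of pants product on the moduli spaces of surfaces with one boundary component, as in \cite{Miller,GRW}. Choose $h$ such that $\kappa_i$ is non-zero on the mapping class group $\Gamma_{h,1}$ of such a surface of genus $h$ \cite{Miller,Morita87}. Letting a diffeomorphism act on $\lfloor g/h\rfloor$ disjoint subsurfaces at once defines a homomorphism $\Gamma_{h,1}\to\Gamma_g$. As $\kappa_i$ is primitive, it pulls back to $\lfloor g/h\rfloor\kappa_i$. Pullback does not increase norms, and a non-zero class has positive norm, so $\|\kappa_i\|\ge c_ig$ for $g\geq h$.\qed

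\section{Applications}

The tautological ring of $\cM_{g,n}$ is generated by the classes $\kappa_i$ and the Euler classes of the marked points, all of which extend to $\Mbar_{g,n}$. By Theorem \ref{thm:A} it consists of bounded classes. In particular we obtain a statement about the three families of mapping class groups whose stable homology is treated in \cite[\S5]{GRW}.

\begin{MainCor}
If the genus is large compared with $k$, then every real cohomology class of degree $k$ of the mapping class group of a closed oriented, non-orientable or spin surface is bounded.
\end{MainCor}

\begin{proof}
Products and pullbacks of bounded classes are bounded. In the oriented case the stable cohomology is generated by the $\kappa_i$ \cite{Harer,MW}. The same holds in the spin case \cite{HarerSpin}. In the non-orientable case it is generated by the classes $\kappa_{2i}$ of the orientation double cover \cite{Wahl,ERW}.
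\end{proof}

This does not survive the passage to infinite genus: the proof of the lower bound in Theorem \ref{thm:B} shows that no $\kappa_i$ is bounded on the stable mapping class group. It also fails outside the stable range. Chan, Galatius and Payne \cite{CGP} show that the top weight quotient of $H^{4g-6}(\cM_g)$ grows at least exponentially with $g$, and by Theorem \ref{thm:A} every class with non-zero image in that quotient is unbounded.

The dual form of Theorem \ref{thm:A} determines where the Gromov seminorm degenerates. It follows from the Hahn--Banach theorem, by which $\|z\|=0$ exactly when all bounded classes vanish on $z$.

\begin{MainCor}
A class in $H_k(\Gamma_g^n;\R)$ has Gromov seminorm zero if and only if it maps to zero in $H_k(\Mbar_{g,n};\R)$.
\end{MainCor}

Finally, unbounded classes cannot be detected on complete algebraic families.

\begin{MainCor}
For an algebraic family of smooth pointed curves over a complex projective variety $B$, every real characteristic class of the family, stable or not, is represented by a bounded singular cocycle on $B$.
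\end{MainCor}

\begin{proof}
The weights of $H^k(B)$ are at most $k$. By strictness of morphisms of mixed Hodge structures \cite{Deligne}, the spaces $H^k(\cM_{g,n})$ and $W_kH^k(\cM_{g,n})$ have the same image in $H^k(B)$. Now apply Theorem \ref{thm:A}.
\end{proof}

\end{document}
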